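\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Ham}{\mathrm{Ham}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cH}{\mathcal H}
\newcommand{\cU}{\mathcal U}

\begin{document}

\title[Distorted Hamiltonian diffeomorphisms]{Distorted Hamiltonian diffeomorphisms and Heisenberg actions on ruled manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Polterovich proved that the Hamiltonian group of a closed symplectic manifold with $\pi_2=0$ has no distorted elements. We show that this fails in the presence of spheres, already in dimension four: the Hamiltonian group of $T^2\times S^2$ contains the integer Heisenberg group. More generally, every finitely generated nilpotent group of class two acts faithfully by Hamiltonian diffeomorphisms on a closed manifold. In dimension six we find Hamiltonian circle actions whose elements of infinite order are arbitrarily distorted, a symplectic counterpart of a theorem of Calegari and Freedman. We also exhibit a flow with linear Hofer growth on $S^2$ which becomes bounded on $T^2\times S^2$. The Heisenberg action is related to the twisted fiberwise involutions of Lindsay and Zhang.
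\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Compactness places strong restrictions on continuous groups of Hamiltonian symmetries, and a recurring problem is to decide which of them persist for discrete groups. For example, a connected nilpotent Lie group acts on a closed manifold by Hamiltonian diffeomorphisms only through an abelian quotient. The discrete form of this restriction is expressed by word length. An element $f$ of infinite order in a group is \emph{distorted} if it lies in a subgroup with a finite generating set $S$ for which $|f^n|_S/n\to0$. The basic example is the center of the Heisenberg group $H_3(\Z)$ of upper unitriangular integer $3\times3$ matrices.

\begin{question}\label{q}
Can the Hamiltonian group of a closed symplectic manifold contain a distorted element? Can it contain $H_3(\Z)$?
\end{question}

The known results are negative. Polterovich \cite{Pol} excluded distortion when $\pi_2(M)=0$, and deduced that non-uniform lattices of higher rank have no interesting Hamiltonian actions on such manifolds. Franks and Handel \cite{FH} excluded it on $S^2$ for maps with at least three fixed points. Irrational rotations are distorted in groups of arbitrary diffeomorphisms \cite{CF,Av,Mi}, but the generators used there do not preserve volume. To our knowledge, no distorted element of a Hamiltonian group of a closed manifold was known. Section \ref{back} gives more background.

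Our first result answers both parts of Question \ref{q} on an irrational ruled surface.

\begin{theorem}\label{main1}
For every symplectic form on $T^2\times S^2$, the group $\Ham(T^2\times S^2)$ contains a copy of $H_3(\Z)$, and hence a distorted element. The same holds for a product symplectic form on $T^2\times F$, whenever $F$ is a closed connected symplectic manifold with a non-trivial Hamiltonian action of $\SU(2)$.
\end{theorem}

Our distorted elements have infinitely many fixed points. By \cite{Pol,FH}, four is the lowest dimension where this can happen.

We follow Lindsay and Zhang \cite[Theorem 4.1]{LZ} in using fiberwise rotations that vary over the base. They turn each fiber of $\Sigma\times S^2$ through the angle $\pi$, about an axis which depends on the base point and comes back reversed along a loop. The result is a symplectic involution that belongs to no circle action. Our maps keep the axis fixed and vary the angle. Over a torus, a shear of the base makes each of them preserve a prescribed product form, and the shears prevent twists along different loops from commuting. Let $z,\theta$ be cylindrical coordinates on $S^2$, with $\theta\in\R/\Z$ and $z=0$ on the equator, and let $\omega=A\,dx\wedge dy+d\theta\wedge dz$. The generators are
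\begin{equation}\label{explicit}
\begin{aligned}
a(x,y,z,\theta)&=(x,\ y-2z/A,\ z,\ \theta+2x),\\
b(x,y,z,\theta)&=(x+2z/A,\ y,\ z,\ \theta+2y).
\end{aligned}
\end{equation}
Each is a product of four involutions, two twisted and two untwisted (Example \ref{lzex}). Reversing the axis of rotation gives a Hamiltonian isotopy from each to the identity. Their commutator is the time-one map of $4z^2/A$, which commutes with both.

This has a consequence for Hofer's norm $\|\cdot\|$.

\begin{cor}\label{hofer}
Let $\phi^t$ be the Hamiltonian flow of $z^2$ on $S^2$. Then $\|\phi^t\|$ grows linearly in $\Ham(S^2)$, whereas $\|\id\times\phi^t\|$ is bounded in $\Ham(T^2\times S^2)$.
\end{cor}

\begin{proof}
Entov and Polterovich \cite{EP} constructed a Hofer-Lipschitz homogeneous quasimorphism on $\Ham(S^2)$. Its value on the time-one map of $h(z)$ is a fixed non-zero multiple of the difference between the mean of $h(z)$ and $h(0)$. This gives the linear growth. On the product, $\id\times\phi^{4n/A}=[a^n,b]$ for all $n\in\Z$, and this has norm at most $2\|b\|$ by conjugation invariance. The intermediate times change the norm by a bounded amount.
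\end{proof}

In higher dimensions the construction is universal for class two.

\begin{theorem}\label{main2}
Every finitely generated nilpotent group of class at most two embeds in the Hamiltonian group of a product of tori and complex projective spaces.
\end{theorem}

In a Heisenberg group, word length grows like $\sqrt n$ along the center. Much stronger distortion occurs for elements of circle actions. Following \cite{CF}, call an element $f$ of infinite order \emph{arbitrarily distorted} if, for every function $\lambda:\mathbb N\to\mathbb N$ tending to infinity, there is a finite set $S$ such that $|f^n|_S\le\lambda(n)$ for infinitely many $n$.

\begin{theorem}\label{main3}
Let $(F,\sigma)$ be a closed connected symplectic manifold, and give $T^2$ area $A$. Suppose that some $C\in\pi_2(F)$ satisfies $c_1(C)=0$ and $\sigma(C)/A\notin\Q$. Regard $\Ham(F)$ as a subgroup of $\Ham(T^2\times F)$. Then:
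\begin{enumerate}
\item every element of infinite order in a Hamiltonian circle action on $F$ is arbitrarily distorted in $\Ham(T^2\times F)$;
\item every countable subgroup of $\Ham(F)$ is contained in a finitely generated subgroup of $\Ham(T^2\times F)$.
\end{enumerate}
\end{theorem}

For instance, the theorem applies to an irrational rotation of the last factor of $T^2\times S^2\times S^2$, for generic areas of the factors.

Theorems \ref{main1} and \ref{main2} are proved in Section \ref{nil}, and Theorem \ref{main3} in Section \ref{circle}. We do not decide whether $\Ham(S^2)$ has distorted elements, and we construct no actions of higher rank lattices.

\section{Preliminaries}

\subsection{Conventions}
We define $X_H$ by $\iota_{X_H}\omega=dH$ and write $\phi_H^t$ for the flow, with $\phi_H=\phi_H^1$. A Hamiltonian is \emph{normalized} if it has mean zero at each time. For two Hamiltonians $H,H'$ we have
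\begin{equation}\label{comp}
\phi_H^t=\phi_{H'}^t\,\phi_K^t,\qquad K_t=(H_t-H'_t)\circ\phi_{H'}^t .
\end{equation}
Commutators are $[f,h]=fhf^{-1}h^{-1}$, so that
\begin{equation}\label{comm}
[fh,g]=f[h,g]f^{-1}\,[f,g].
\end{equation}
Throughout, $(F,\sigma)$ is a closed connected symplectic manifold.

\subsection{Fiberwise Hamiltonian diffeomorphisms}
Let $T=\R^{2n}/\Z^{2n}$ carry a constant symplectic form $\omega_T$. An integral covector $\ell$ defines a map $\ell:T\to\R/\Z$, and a constant vector $v_\ell$ with $\iota_{v_\ell}\omega_T=d\ell$. The pairing $\ell(v_m)=\omega_T(v_\ell,v_m)$ is antisymmetric.

Let $\Lambda$ be the group, under pointwise multiplication, of loops $f:\R/\Z\to\Ham(F)$ that are joined to the constant loop $\id$ by a smooth family of loops. The next lemma is a form of the standard suspension construction.

\begin{lemma}\label{lift}
Fix $\ell\neq0$. For each $f\in\Lambda$ there is a unique symplectomorphism of $T\times F$ of the form
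\begin{equation}\label{form}
\hat f(p,s)=\bigl(p+\eta(\ell(p),s)\,v_\ell,\ f(\ell(p))\,s\bigr),
\end{equation}
where $\eta:\R/\Z\times F\to\R$ is smooth and has mean zero on each $\{x\}\times F$. The map $f\mapsto\hat f$ is a homomorphism $\Lambda\to\Ham(T\times F)$.
\end{lemma}

\begin{proof}
Let $f_t$ be a family of loops with $f_0=\id$ and $f_1=f$. Let $K_t(x,\cdot)$ be the normalized Hamiltonian generating $t\mapsto f_t(x)$. The function $K_t(\ell(p),s)$ on $T\times F$ has Hamiltonian vector field $(\partial_xK_t\cdot v_\ell,\ X_{K_t(x,\cdot)})$. Since $\ell(v_\ell)=0$, its flow preserves $\ell$. Its time-one map therefore has the form \eqref{form}, with
$$\eta(x,s)=\int_0^1(\partial_xK_t)(x,f_t(x)s)\,dt .$$
This has mean zero in $s$, because each $f_t(x)$ preserves volume.

Maps of the form \eqref{form} are closed under composition and inversion, and their loops multiply pointwise. It thus remains to prove uniqueness for the constant loop $\id$. In that case the map pulls the symplectic form back to itself plus $d\eta\wedge d\ell$. If the map is symplectic, then $\eta$ is independent of $s$, and so it is zero.
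\end{proof}

The proof shows that $\hat f$ is the time-one map of $K_t(\ell(p),s)$. A constant loop $h$ lifts to $\id\times h$.

\subsection{Generators of Hamiltonian groups}
For an open Darboux ball $U\subset F$, let $G_U$ be the group of time-one maps of normalized Hamiltonians compactly supported in $U$. This is the kernel of the Calabi homomorphism of $U$.

\begin{theorem}[Banyaga \cite{Ba}]\label{ban}
The groups $\Ham(F)$ and $G_U$ are simple.
\end{theorem}

We also need Banyaga's fragmentation lemma, in the following form.

\begin{lemma}\label{frag}
There is a finite set $D\subset\Ham(F)$ such that the subgroups $dG_Ud^{-1}$, $d\in D$, generate $\Ham(F)$.
\end{lemma}

\begin{proof}
Choose a smaller ball $U'\Subset U$ and elements $d_1,\dots,d_r$ such that the sets $d_i(U')$ cover $F$. It suffices to treat $\phi_H$ for $H$ normalized and $C^1$-small.

Split $H$ by a partition of unity. Since $F$ is connected, we can correct the means of the summands with fixed bump functions supported in the overlaps. This gives $H=H^1+\dots+H^r$, with each $H^i$ small, normalized and supported in $d_i(U')$. By \eqref{comp}, $\phi_{H^1+\dots+H^i}=\phi_{H^1+\dots+H^{i-1}}\phi_{K^i}$, where $K^i$ is normalized and compactly supported in $d_i(U)$.
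\end{proof}

With the $C^\infty$ topology, $\Ham(F)$ is closed in $\mathrm{Diff}(F)$ by Ono's proof of the flux conjecture \cite{On}. It is therefore a Polish group. We use two facts about such groups \cite[Theorems 21.6 and 9.9]{Ke}. A continuous image of a Polish space has the Baire property. If a non-meager set $X$ has the Baire property, then $XX^{-1}$ is a neighborhood of the identity (Pettis).

\subsection{Background on Question \ref{q} and related work}\label{back}
The restriction on Lie groups mentioned in the introduction goes back to Delzant \cite{De}. If $\{f,g\}=h$ and $\{f,h\}=0$ on a closed manifold, then $g$ changes at a constant rate along each orbit of $f$, which forces $h=0$. In particular, the action in Theorem \ref{main1} does not extend to a smooth Hamiltonian action of the real Heisenberg group, for any symplectic form.

Polterovich's proof \cite{Pol} uses the action difference between two fixed points, which grows linearly under iteration. Gal and K\k{e}dra \cite{GK} gave another proof by means of a cocycle. When there are spheres of non-zero area, the action difference is defined only modulo these areas.

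Finite Heisenberg groups act on $T^2\times S^2$ smoothly \cite{CPS}, and symplectically for suitable forms \cite{Mu1}. These actions translate the base. In contrast, Mundet i Riera \cite{Mu2} proved that the finite subgroups of the Hamiltonian group of a closed manifold have abelian subgroups of bounded index. Theorem \ref{main1} shows that infinite nilpotent subgroups behave differently. Twisting a sphere by a circle coordinate of $T^2$ also appears in McDuff's examples of non-isotopic symplectic forms \cite{Mc}.

The proof of Theorem \ref{main3} follows the scheme of Calegari--Freedman \cite{CF}, Avila \cite{Av} and Militon \cite{Mi}. One stores a sequence of maps in disjoint supports inside one diffeomorphism, and recovers them by commutators. In those papers the supports are first shrunk by a contraction, which is impossible here. We instead cut a map of $F$ into thin slices over a circle in $T^2$, almost all of which are translates of one another. Only seven slices per map need to be stored. The translation comes from a sphere of Chern number zero; such spheres are used for a different purpose by Jiao and Yuan \cite{JY}.

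\section{Nilpotent Hamiltonian actions on ruled manifolds}\label{nil}

\subsection{Construction of the Heisenberg action}
Suppose that $\SU(2)$ acts non-trivially on $F$ by Hamiltonian diffeomorphisms. Identify $\SU(2)$ with the unit quaternions. Let $R^x$, $x\in\R/\Z$, be the action of $\exp(2\pi x\mathbf i)$, and let $\mu$ be its normalized Hamiltonian. This circle acts non-trivially, since its conjugates cover $\SU(2)$. On $S^2$ it is the rotation $\theta\mapsto\theta+2x$, and $\mu=2z$.

For an integral covector $\ell$ and $t\in\R$, define diffeomorphisms of $T\times F$ by
$$a_\ell(p,s)=\bigl(p+\mu(s)v_\ell,\ R^{\ell(p)}s\bigr),\qquad c^t(p,s)=\bigl(p,\ R^{t\mu(s)}s\bigr).$$
The second is the Hamiltonian flow of $\mu^2/2$.

\begin{lemma}\label{isham}
Each $a_\ell$ is a Hamiltonian diffeomorphism.
\end{lemma}

\begin{proof}
We may assume that $\ell\ne0$. On the cover $\R^{2n}\times F$, the map $a_\ell$ lifts to the time-one map of $\ell\cdot\mu$. Hence it is symplectic.

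Choose a path $\mathbf u_t$ of unit imaginary quaternions from $-\mathbf i$ to $\mathbf i$, and put
$$f_t(x)=\exp(\pi x\,\mathbf u_t)\exp(\pi x\,\mathbf i).$$
Both factors change sign under $x\mapsto x+1$, so each $f_t$ is a loop. Moreover $f_0=1$ and $f_1(x)=\exp(2\pi x\mathbf i)$. Thus the loop $R$ lies in $\Lambda$. Since $\mu$ is normalized, the uniqueness in Lemma \ref{lift} gives $a_\ell=\hat R$, and this is Hamiltonian.
\end{proof}

Let $N_T$ be the set of pairs $(\ell,t)$, with $\ell$ an integral covector and $t\in\R$, under the group law
$$(\ell,t)(m,t')=\bigl(\ell+m,\ t+t'+\ell(v_m)\bigr).$$

\begin{prop}\label{heis}
The map $(\ell,t)\mapsto a_\ell c^t$ is an injective homomorphism $N_T\to\Ham(T\times F)$.
\end{prop}

\begin{proof}
All these maps preserve $\mu$, so $c^t$ commutes with $a_\ell$. We also have
$$a_\ell a_m(p,s)=\bigl(p+\mu(s)(v_\ell+v_m),\ R^{\ell(p)+m(p)+\mu(s)\ell(v_m)}s\bigr),$$
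that is, $a_\ell a_m=a_{\ell+m}c^{\ell(v_m)}$. So the map is a homomorphism.

Suppose that $a_\ell c^t=\id$. Then $\mu(s)v_\ell\in\Z^{2n}$ for all $s$. The values of $\mu$ fill an interval, so $\ell=0$. Next, consider the non-empty open set where $d\mu\neq0$. There the circle action has finite stabilizers, so $t\mu$ takes only rational values. Hence $t=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Every symplectic form on $T^2\times S^2$ is symplectomorphic to a product form \cite{LM}, and every area form on $T^2$ is diffeomorphic to a constant one. So we may work on $T^2\times F$ with $\omega_T=A\,dx\wedge dy$. Then $v_x=(0,-1/A)$ and $v_y=(1/A,0)$.

Put $a=a_x$, $b=a_y$ and $c=c^{2/A}$. For $F=S^2$, the first two are the maps \eqref{explicit}. By Proposition \ref{heis}, $[a,b]=c$, the element $c$ commutes with $a$ and $b$, and the elements $a^ib^jc^k$ are pairwise distinct. Therefore $\langle a,b\rangle\cong H_3(\Z)$. Finally, $c^{n^2}=[a^n,b^n]$ has length at most $4n$. Since word length is subadditive, $c$ is distorted.
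\end{proof}

\subsection{Nilpotent groups of class two}

\begin{proof}[Proof of Theorem \ref{main2}]
A finitely generated nilpotent group is residually finite and has a finite torsion subgroup. It therefore embeds in the product of its torsion-free quotient and a finite group. A finite group embeds in some $\mathrm{PU}(N+1)\subset\Ham(\mathbb{CP}^N)$. So we may assume that our group $G$ is torsion-free and non-trivial.

By Mal'cev's theorem, $G$ embeds in $\Q^d\times\Q^r$, for some $d,r\ge1$, with a group law
$$(u,w)(u',w')=\bigl(u+u',\ (w_j+w'_j+\langle u,B_ju'\rangle)_{j}\bigr).$$
Here the $B_j$ are rational skew-symmetric matrices. After rescaling the coordinates, the $B_j$ are integral and $u\in\Z^d$ for all elements of $G$.

Take $T=T^{2d}$ with a standard form, so that $\ell(v_m)=\langle\ell_1,m_2\rangle-\langle\ell_2,m_1\rangle$ for $\ell,m\in\Z^d\times\Z^d$. For each $j$, the map
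$$(u,w)\longmapsto\bigl((u,B_ju),\ 2w_j\bigr)$$
is a homomorphism $G\to N_T$. The product of these $r$ homomorphisms is injective. By Proposition \ref{heis}, $G$ embeds in $\Ham\bigl((T^{2d}\times S^2)^r\bigr)$.
\end{proof}

\section{Distortion of Hamiltonian circle actions}\label{circle}

In this section $F$ and $C$ satisfy the hypotheses of Theorem \ref{main3}. No surface satisfies them, so $\dim F\ge4$. We write $T^2=\R^2/\Z^2$ with the form $A\,dx\wedge dy$, and $\hat f$ always denotes the lift of Lemma \ref{lift} for $\ell=x$. We will deduce Theorem \ref{main3} from the following statement.

\begin{theorem}\label{uniform}
There are neighborhoods $\cU_k$ of the identity in $\Ham(F)$ and integers $\ell_k$, for $k\ge1$, with the following property. For every sequence $h_k\in\cU_k$ there is a finite set $S\subset\Ham(T^2\times F)$ such that $|\id\times h_k|_S\le\ell_k$ for all $k$.
\end{theorem}

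\subsection{A Hamiltonian translation}
A translation of $T^2$ by an irrational amount is not Hamiltonian. Over a small ball in $F$, however, one can be realized by twisting the fiber along the $y$-circle.

\begin{prop}\label{transl}
There are a Darboux ball $B\subset F$, an irrational number $\beta$, and $\tau\in\Ham(T^2\times F)$ such that $\tau(x,y,s)=(x+\beta,y,s)$ for all $s\in B$.
\end{prop}

\begin{proof}
Represent $C$ by a smooth map $u:[0,1]^2\to F$ which equals a point $s_0$ near the boundary. Since $c_1(C)=0$, the bundle $u^*TF$ has a symplectic frame that is constant near the boundary. The Darboux theorem with parameters gives a smooth family of symplectic embeddings $e_{y,t}$ of a small ball, centered at $u(y,t)$. We may take it equal to a fixed embedding $e$ near the boundary of the square.

For each $y$, the path $t\mapsto e_{y,t}$ is generated on the image of $e_{y,t}$ by a unique Hamiltonian vanishing at the center. Cut this Hamiltonian off outside the concentric ball of half the radius. We obtain a smooth function $K_t(y,s)$ on $[0,1]\times\R/\Z\times F$, which vanishes for $y$ near $0$. Let $B$ be the image under $e$ of the smaller ball. For each $y$, the time-one map of $K_t(y,\cdot)$ is the identity on $B$.

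Now view $K$ as a Hamiltonian on $T^2\times F$. Its flow preserves $y$, and on $T^2\times B$ its time-one map has the form $(x+\delta(y,s),y,s)$. Because this map is symplectic, $\delta$ depends only on $y$. The circle $\{0\}\times\R/\Z\times\{s_0\}$ sweeps out a cylinder of symplectic area $\pm A\int_0^1\delta\,dy\pm\sigma(C)$. This area is zero, as the isotopy is Hamiltonian. Hence $\beta:=\int_0^1\delta\,dy=\pm\sigma(C)/A$ is irrational.

The function $\beta-\delta$ has mean zero, so $(x,y)\mapsto(x+\beta-\delta(y),y)$ is a Hamiltonian diffeomorphism of $T^2$. Composing with it gives $\tau$.
\end{proof}

Let $\Lambda_B\subset\Lambda$ consist of the loops $x\mapsto\phi_{K(x,\cdot)}$, where $K_t(x,s)$ is smooth, normalized in $s$, and compactly supported in $B$. This is a subgroup invariant under translations of $x$. For $f\in\Lambda_B$, the map $\hat f$ is generated by $K_t(x,s)$, and $K_t\circ\tau^{-1}=K_t(x-\beta,s)$. Therefore
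\begin{equation}\label{shift}
\tau\,\hat f\,\tau^{-1}=\widehat{f(\,\cdot-\beta)}\qquad\text{for } f\in\Lambda_B .
\end{equation}

\subsection{Words of bounded length near the identity}
Identify $B$ with a round ball in complex Euclidean space, and let $\SU(2)$ act on the first two coordinates. Let $g$ be the involution of $B$ given by $-1\in\SU(2)$, and let $U\Subset B$ be a concentric ball.

Denote by $\cH$ the separable Fr\'echet space of normalized Hamiltonians on $[0,1]\times F$ supported in $[0,1]\times\overline U$. For $H\in\cH$, the commutator $[\phi^t_H,g]$ is supported in $\overline U$. Extending it by the identity, we regard it as an element of $\Ham(F)$.

\begin{lemma}\label{baire}
There are a finite set $E\subset\Ham(F)$ and integers $N,L$ with the following property. For every neighborhood $V$ of $0$ in $\cH$, there is a neighborhood $\cU$ of the identity in $\Ham(F)$ each of whose elements is a product, in some order, of at most $L$ elements of $E^{\pm1}$ and at most $2N$ elements $[\phi_K,g]^{\pm1}$ with $K\in V$.
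\end{lemma}

\begin{proof}
The commutators $[\alpha,g]$ with $\alpha\in G_U$ generate a non-trivial subgroup of $G_U$. It is normal by \eqref{comm}, so it equals $G_U$ by Theorem \ref{ban}. By Lemma \ref{frag}, $\Ham(F)$ is then the union of the images of the countably many continuous maps
$$\Phi:\cH^N\to\Ham(F),\qquad\Phi(H_1,\dots,H_N)=\prod_{i=1}^Nd_i[\phi_{H_i},g]^{\epsilon_i}d_i^{-1},$$
where $N\geq1$, $d_i\in D$ and $\epsilon_i=\pm1$. Fix one such $\Phi$ with non-meager image.

Since $\cH^N$ is second countable, the union of all its open subsets with meager image has meager image. So there is a point $H^0\in\cH^N$ all of whose neighborhoods have non-meager image.

Put $\alpha_i=\phi_{H_i^0}$. By \eqref{comp} we have $\phi_{H_i}=\alpha_i\phi_{K_i}$, where $K_i\in\cH$ depends continuously on $H_i$ and vanishes for $H_i=H_i^0$. By \eqref{comm},
$$[\phi_{H_i},g]=\alpha_i[\phi_{K_i},g]\alpha_i^{-1}\,[\alpha_i,g].$$
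Let $E$ consist of the elements $d_i$, $\alpha_i$ and $[\alpha_i,g]$. Given $V$, choose an open neighborhood $W$ of $H^0$ on which all $K_i$ lie in $V$. By Pettis's theorem, $\cU=\Phi(W)\Phi(W)^{-1}$ is a neighborhood of the identity. It has the required property with $L=10N$.
\end{proof}

The point is that $E$, $N$ and $L$ do not depend on $V$. A more precise form of local perfectness has been proved by Edtmair \cite{Ed}; we do not need it.

\subsection{Slicing a constant loop}

\begin{lemma}\label{slice}
For every $\varepsilon>0$ there are smooth functions $\chi_1,\dots,\chi_7:\R/\Z\to[0,1]$, each supported in an interval of length less than $\varepsilon$, with the following property. Let $\gamma$ be a map from $[0,1]$ to a group, with $\gamma(0)=1$. Then the constant loop $\gamma(1)$ is a product of translates, by multiples of $\beta$, of the loops $(\gamma\circ\chi_i)^{\pm1}$. The word expressing it does not depend on $\gamma$.
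\end{lemma}

\begin{proof}
Take $q$ so large that the points $x_j=j\beta$, $0\le j<q$, cut the circle into arcs shorter than $\varepsilon/2$. By the three-gap theorem \cite{So}, these arcs have at most three different lengths.

Let $\chi_1$ equal $1$ near $0$, with support within a third of the shortest length from $0$. Put $\chi=\sum_j\chi_1(\cdot-x_j)$. The summands have disjoint supports, so $\gamma\circ\chi$ is a product of translates of $\gamma\circ\chi_1$.

The loop $\rho=(\gamma\circ\chi)^{-1}\gamma(1)$ is trivial near every $x_j$. It is thus a product of loops $\rho_J$, one supported in each arc $J$. If two arcs have the same length, the corresponding loops differ by a translation through a multiple of $\beta$.

For one arc $J$ of each length, choose $\chi''$ equal to $1$ near $J$ and supported in an interval of length less than $\varepsilon$. Let $\chi'$ equal $\chi$ on $J$ and $\chi''$ elsewhere. This is smooth, since both equal $1$ near the ends of $J$. Then $\rho_J=(\gamma\circ\chi')^{-1}(\gamma\circ\chi'')$. We have used at most seven functions, and $\gamma(1)=(\gamma\circ\chi)\rho$.
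\end{proof}

\subsection{Recovering the slices}
For $n\ge1$, let $J_n=[10^{-n},2\cdot10^{-n}]\subset\R/\Z$, and let $I_n$ be its middle third. Fiberwise rotations about two different axes allow us to single out each of these intervals.

\begin{lemma}\label{select}
There are $u,u'\in\Lambda_B$ and loops $\zeta_n\in\Lambda_B$, for $n\geq1$, such that:
\begin{enumerate}
\item $\hat\zeta_n$ lies in the group generated by $\tau,\hat u,\hat u'$;
\item $\zeta_n(x)=\id$ for $x\notin J_n$;
\item $\zeta_n(x)$ agrees with $g$ on $\overline U$ for $x\in I_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\xi\in\mathfrak{su}(2)$, let $Q_\xi$ be the quadratic Hamiltonian generating $\exp(t\xi)$ on $B$. Multiply it by a fixed radial cut-off, equal to $1$ near $\overline U$ and compactly supported in $B$, and call the result $h_\xi$. It is normalized because $\xi$ is traceless. Its flow preserves the radius, and so agrees with $\exp(t\xi)$ on $\overline U$.

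Choose $\psi_n$ supported in $J_n$ and equal to $1$ on $I_n$. Choose $t_n\in[4\cdot10^{-n},5\cdot10^{-n}]$ congruent to a multiple of $\beta$ modulo $1$. Let $u(x)$ and $u'(x)$ be the time-one maps of
$$\sum_n\psi_n(x)\,h_{\xi_n}\qquad\text{and}\qquad\sum_n\psi_n(x-t_n)\,h_{\xi'_n}.$$
We take $\xi_n,\xi'_n$ so small that both series converge in $C^\infty$. By continuity, commutators of arbitrarily small elements of $\SU(2)$ realize all sufficiently small rotation angles. We can therefore also arrange that $[\exp\xi_n,\exp\xi'_n]$ has eigenvalues $e^{\pm i\pi/M_n}$ for some positive integer $M_n$. Its $M_n$-th power is then $-1$.

The translate $u'(\cdot+t_n)$ is supported in the closure of the union of the intervals $J_l+t_l-t_n$. For $l=n$ this interval is $J_n$. For $l<n$ it lies in $[4\cdot10^{-l},7\cdot10^{-l}]$, and for $l>n$ it lies in $(-1/2,0)$. In the last two cases it meets none of the intervals $J_r$. Hence
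$$\zeta_n=[u,\ u'(\cdot+t_n)]^{M_n}$$
satisfies (2) and (3). Property (1) follows from \eqref{shift}.
\end{proof}

\begin{prop}\label{store}
There are neighborhoods $V_j$ of $0$ in $\cH$ and integers $L_j$, for $j\geq1$, with the following property. For every sequence $H_j\in V_j$ there is a set $S_0\subset\Ham(T^2\times F)$ of at most four elements such that $|\id\times[\phi_{H_j},g]|_{S_0}\le L_j$ for all $j$.
\end{prop}

\begin{proof}
Assign to $j$ the seven indices $n=7j-6,\dots,7j$, and write $j=j(n)$. Apply Lemma \ref{slice} with $\varepsilon$ smaller than the length of $I_{7j}$. Since $\beta$ is irrational, we can translate the seven resulting functions by multiples of $\beta$ so that they are supported in the seven intervals $I_n$. Call the translated functions $\chi_n$. They still satisfy the conclusion of Lemma \ref{slice}.

Choose $V_j$ so that, for $H\in V_j$ and $j(n)=j$, the function $\chi_n(x)H_{t\chi_n(x)}(s)$ has $C^n$ norm at most $2^{-n}$. Given $H_j\in V_j$, the sum
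$$K_t(x,s)=\sum_n\chi_n(x)\,(H_{j(n)})_{t\chi_n(x)}(s)$$
is then smooth. It defines a loop $f\in\Lambda_B$ with
$$f(x)=\phi_{H_{j(n)}}^{\chi_n(x)}\quad\text{for }x\in I_n,\qquad f(x)=\id\quad\text{elsewhere}.$$

Put $\gamma_j(t)=[\phi^t_{H_j},g]$. By Lemma \ref{select}, and because $f(x)$ is supported in $\overline U$, we have
$$[f,\zeta_n]=\gamma_{j(n)}\circ\chi_n .$$
Let $S_0=\{\tau,\hat u,\hat u',\hat f\}$. The lift of $\gamma_{j(n)}\circ\chi_n$ is thus a word in $S_0$ whose length depends only on $n$. By Lemma \ref{slice} and \eqref{shift}, the lift $\id\times\gamma_j(1)$ of the constant loop $\gamma_j(1)$ is a word in $S_0$ whose length depends only on $j$.
\end{proof}

\subsection{Proof of the main result}

\begin{proof}[Proof of Theorem \ref{uniform}]
Take $E,N,L$ from Lemma \ref{baire}. Divide the positive integers into consecutive blocks $P_1,P_2,\dots$ of size $2N$. Let $\cU_k$ be the neighborhood given by Lemma \ref{baire} for $V=\bigcap_{j\in P_k}V_j$, and put $\ell_k=L+\sum_{j\in P_k}L_j$.

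Each $h_k\in\cU_k$ is a product of at most $L$ elements of $E^{\pm1}$ and of the elements $[\phi_{H_j},g]^{\pm1}$, $j\in P_k$, for suitable $H_j\in V_j$. Here we take $H_j=0$ for any index that is not needed. Apply Proposition \ref{store} to the sequence $(H_j)$, and set $S=S_0\cup(\id\times E)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
(1) Let $f$ be an element of infinite order in a circle action, and let $\lambda(n)\to\infty$. There are arbitrarily high powers of $f$ arbitrarily $C^\infty$-close to the identity. So we can choose $n_1<n_2<\cdots$ with $f^{n_k}\in\cU_k$ and $\lambda(n_k)\ge\ell_k$. Apply Theorem \ref{uniform} to $h_k=f^{n_k}$, and add $\id\times f$ to $S$.

(2) The time-one maps of autonomous Hamiltonians generate a normal subgroup of $\Ham(F)$, which is the whole group by Theorem \ref{ban}. Hence any countable subgroup lies in a group generated by a sequence $\phi_{H_1},\phi_{H_2},\dots$ of such maps. For large $M_k$, the element $h_k=\phi_{H_k}^{1/M_k}$ lies in $\cU_k$. By Theorem \ref{uniform}, a single finitely generated group contains every $\id\times h_k$, and so every $\id\times\phi_{H_k}$.
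\end{proof}

\begin{remark}
The proof of (1) applies to every $f\in\Ham(F)$ of infinite order whose positive powers accumulate at the identity in the $C^\infty$ topology. This is the class of recurrent elements considered in \cite{Av,Mi}.
\end{remark}

\section{Examples}

We first make the relation with the involutions of \cite{LZ} explicit.

\begin{example}\label{lzex}
For an integral covector $\ell$ on $T^2$, define
$$q_\ell(p,z,\theta)=\bigl(p-z\,v_\ell,\ -z,\ \ell(p)-\theta\bigr).$$
This is a symplectic involution of $T^2\times S^2$ with its product form. Its second component is the half-turn about the horizontal axis $2\theta=\ell(p)$. For $\ell=0$ the axis is constant. For primitive $\ell$, the fixed point set $\{z=0,\ 2\theta=\ell(p)\}$ is a connected bisection, as in \cite[Theorem 4.1]{LZ}. The generators \eqref{explicit} are
$$a=(q_xq_0)^2,\qquad b=(q_yq_0)^2 .$$
\end{example}

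The last example shows that Theorem \ref{main3} applies to products of surfaces.

\begin{example}
Let $F=S^2\times S^2$, with factors of areas $b_1$ and $b_2$ such that $(b_1-b_2)/A$ is irrational. The difference of the two sphere classes has Chern number zero, so Theorem \ref{main3} applies. Every irrational rotation of either sphere is therefore arbitrarily distorted in $\Ham(T^2\times S^2\times S^2)$. Moreover, one finitely generated subgroup of this group contains all rational rotations of that sphere about a fixed axis, and hence a copy of $\Q/\Z$.

The hypothesis passes from $F$ to $F\times F'$ for any closed connected symplectic manifold $F'$. So an element of infinite order in any Hamiltonian circle action becomes arbitrarily distorted after taking the product with this fixed $6$-manifold.
\end{example}

\end{document}
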